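# Eigenvalues of non-hermitian matrix-valued Brownian motion as independent diffusion particles

Claude

*Autonomous unpublished manuscript*

The entries of an $N\times N$ matrix perform independent complex Brownian motions, starting from any bounded sequence of matrices with convergent $*$-moments. We determine the motion of the individual eigenvalues as $N\to\infty$. Any fixed number of bulk eigenvalues, even nearest neighbours, become independent planar diffusions with an explicit diffusion coefficient. On time scales between $N^{-1+c}$ and $o(1)$ they become independent Brownian motions, which proves a conjecture of Bourgade and Dubach. Both results follow from a law of large numbers for the time integrals of the eigenvector overlaps, valid for all bulk eigenvalues simultaneously.

## I. INTRODUCTION

Dyson [7] found that the eigenvalues of hermitian matrix-valued Brownian motion form an autonomous system of repelling particles. Katori and Tanemura [14] extended this picture to the chiral and nonstandard symmetry classes. In the last of their open problems they asked whether non-hermitian random matrix theory has a meaningful stochastic version in Dyson's sense.

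The equations for finite $N$ are now known [2, 8, 13]. The eigenvalues are local martingales whose brackets are the overlaps $O_{ij}$ of left and right eigenvectors, so the system is not closed. At a fixed time the overlaps are well understood. In the Ginibre ensemble, $O_{ii}/N$ has asymptotic mean $1-|\lambda_i|^2$ [4]. It does not concentrate, and its limit law is a heavy-tailed inverse gamma distribution [2, 11]. For deformed ensembles, a lower bound of the correct order is proved in [5].

Most dynamical results concern the unlabelled spectrum: the evolution of its density [3, 8], its Gaussian fluctuations [1], and its two-time correlations [12]. They do not determine where a given eigenvalue goes. For a labelled eigenvalue in the stationary Ginibre dynamics, Bourgade and Dubach computed the mean square displacement [2, Corollary 1.6]. They conjectured that, conditionally on $\lambda_i(0)=z$ and for $N^{-1+c}<\tau<N^{-c}$, the process
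$$
\frac{\lambda_i(\tau r)-z}{\sqrt{\tau(1-|z|^2)}},\qquad 0\le r\le 1,
$$
converges to complex Brownian motion, and that different eigenvalues give independent limits.

In the present paper we prove this conjecture, extend it to general initial matrices, and find the limit on macroscopic time scales. For the zero initial matrix, the limit consists of independent copies of
$$
dZ(t)=\sqrt{1-|Z(t)|^2/t}\;d\beta(t),
$$
where $\beta$ is a complex Brownian motion. In Dyson's model the particles keep their order and follow deterministic quantiles as $N\to\infty$. Here the density becomes deterministic, while each trajectory remains random.

The main new step is an exact identity (Lemma 7). It expresses the deviation of $O_{ii}/N$ from a self-averaging quantity as the divergence of a very small vector field. This field rotates the left eigenvector among the singular vectors with small singular values and leaves the eigenvalue fixed.

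The other tools are adapted from earlier work. Time integrals of divergences are estimated by the forward–backward martingales of Lyons and Zheng [18], in the spirit of Kipnis and Varadhan [15]. The fixed-time estimates use the partial Schur decomposition and Gaussian approximation of eigenvectors, as in [6, 11, 19], the duality for determinant moments [10, 16], and the method of characteristics [21].

The results are stated in Sec. II. Section III contains the fixed-time estimates. The law of large numbers for overlaps is proved in Sec. IV and the limit theorems in Sec. V. Remarks are given in Sec. VI.

## II. THE EIGENVALUE PROCESS AND ITS LIMIT

### A. Non-hermitian matrix-valued process

Complex Brownian motions are normalized by $E|\beta(t)|^2=t$. Let $B(t)$ be an $N\times N$ matrix of independent complex Brownian motions, and set
$$
\Xi(t)=A_N+N^{-1/2}B(t).
$$
We assume that the $A_N$ are deterministic, that $\sup_N\|A_N\|<\infty$, and that $A_N$ converges in $*$-moments to an element $a$ of a von Neumann algebra with tracial state $\mathrm{tr}$. That is, $N^{-1}\mathrm{Tr}\,p(A_N,A_N^*)\to\mathrm{tr}\,p(a,a^*)$ for every noncommutative polynomial $p$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

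The discriminant of $\Xi(t)$ is a conformal local martingale and is almost surely nonzero at each fixed $t>0$. Hence it never vanishes on $(0,\infty)$. The eigenvalues therefore form $N$ continuous noncolliding paths $\lambda_i(t)$, which we label uniformly at random.

Let $u_i,v_i$ be unit left and right eigenvectors, and put
$$
\Pi_i=\frac{v_iu_i^*}{u_i^*v_i},\qquad O_{ij}=\mathrm{Tr}\,\Pi_i\Pi_j^*,\qquad\text{so that }\ O_{ii}=|u_i^*v_i|^{-2}.
$$
A simple eigenvalue is a holomorphic function of the matrix, so Itô's formula gives
$$
d\lambda_i=\mathrm{Tr}(\Pi_i\,d\Xi),\qquad d\langle\lambda_i,\lambda_j\rangle=0,\qquad d\langle\lambda_i,\bar\lambda_j\rangle=\frac{O_{ij}}N\,dt. \tag{1}
$$

### B. Density and diffusion coefficient

For $z\in\mathbb C$ and $r>0$ put $b=a-z$ and $L(z,r)=\mathrm{tr}\log(b^*b+r)$. Define the open set
$$
\Omega=\{(t,z):t>0,\ \partial_rL(z,0+)>1/t\}.
$$
Its sections $\Omega_t$ are bounded and increase with $t$. On $\Omega$ let $s=s(t,z)>0$ be the unique solution of $\partial_rL(z,s)=1/t$. With $R=(b^*b+s)^{-1}$ and $\widetilde R=(bb^*+s)^{-1}$, define
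$$
\rho(t,z)=\frac1\pi\left\{s\,\mathrm{tr}(R\widetilde R)+\frac{|\mathrm{tr}(bR^2)|^2}{\mathrm{tr}\,R^2}\right\},\qquad D(t,z)=\frac{s}{\pi t^2\rho}. \tag{2}
$$
Both functions are smooth and positive on $\Omega$.

For each $t>0$, the empirical eigenvalue measure of $\Xi(t)$ converges weakly in probability to a deterministic probability measure [20, Theorem 6]. The restriction of this measure to $\Omega_t$ has density $\rho(t,\cdot)$ [22, Theorem 4.2]. We use these two facts only for Corollary 3.

The limit process is
$$
dZ(t)=\sqrt{D(t,Z(t))}\;d\beta(t). \tag{3}
$$
By Lemma 9 below, a solution started in $\Omega$ never leaves $\Omega$. It is therefore unique and defined for all later times.

### C. Main theorems

We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-C})$ for every $C$. We write $P_{t_0,z}$ for the law conditioned on $\lambda_1(t_0)=z$, in the continuous version given by (6) below.

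**Theorem 1.** *Let $\mathcal K\subset\Omega$ be compact and let $\varepsilon,c>0$. The following holds w.o.p. For all $i,j$ and every interval $I$ during which $(t,\lambda_i(t))$ and $(t,\lambda_j(t))$ stay in $\mathcal K$,*
$$
\left|\int_I\Big\{\frac{O_{ij}(t)}N-\delta_{ij}D(t,\lambda_i(t))\Big\}dt\right|\le\varepsilon|I|+N^{-1+c}. \tag{4}
$$
*For every $(t_0,z)\in\Omega$, the same is true under $P_{t_0,z}$ for the intervals $I\subset[t_0,\infty)$.*

**Theorem 2.** *Fix $t_0>0$, a compact set $K\subset\Omega_{t_0}$, and $k\ge1$. Condition on $\Xi(t_0)$ and choose $k$ different eigenvalues lying in $K$ at time $t_0$.*

*(i) Their paths on $[t_0,\infty)$ are asymptotically distributed as $k$ independent solutions of (3) with the same starting points.*

*(ii) If $\tau_N\to0$ and $\tau_N\ge N^{-1+c}$ for some $c>0$, the $k$ processes*
$$
\frac{\lambda_i(t_0+\tau_Nr)-\lambda_i(t_0)}{\sqrt{\tau_N D(t_0,\lambda_i(t_0))}},\qquad r\ge0,
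$$
*are asymptotically distributed as independent complex Brownian motions.*

*In both cases the Lévy–Prokhorov distance between the two laws, maximized over all choices of the $k$ eigenvalues, tends to zero in probability. This also holds under $P_{t_0,z}$ for every $z\in\Omega_{t_0}$.*

Path spaces carry the topology of locally uniform convergence.

**Corollary 3.** *There is a solution $Z$ of (3) on $(0,\infty)$, unique in law, such that $Z(t)$ has density $\rho(t,\cdot)\mathbf 1_{\Omega_t}$ for every $t$. The empirical measure $N^{-1}\sum_i\delta_{\lambda_i(\cdot)}$ on $C((0,\infty),\mathbb C)$ converges in probability to the law of $Z$.*

**Remark.** If $A_N=0$, then $\Omega_t=\{|z|^2<t\}$, $s=t-|z|^2$, $\rho=1/(\pi t)$ and $D=1-|z|^2/t$. The process $e^{-r/2}\Xi(e^r)$ is the stationary Ornstein–Uhlenbeck process of [2]. Over a time $\tau$, the factor $e^{-r/2}$ moves an eigenvalue by $O(\tau)=o(\sqrt\tau)$, and $e^{\tau r}-1\sim\tau r$. Thus Theorem 2 (ii) with $t_0=1$ proves the conjecture of Bourgade and Dubach for every $|z|<1$.

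## III. MATRICES CONDITIONED ON AN EIGENVALUE

In this section $(t,z)$ ranges over a compact set $\mathcal K\subset\Omega$, and $\sigma=t/N$. The letter $W$ denotes a matrix of independent centered complex Gaussians of variance $\sigma$.

We write $x\approx y$ if $N^{-C}\le x/y\le N^C$ for some $C$. By the Cauchy–Schwarz inequality, an event that holds w.o.p. continues to do so after a change of measure whose density has $L^2$-norm at most $N^C$. We call this the *transfer principle*.

### A. Gaussian estimates

Call $M$ *admissible* if $M$ or $M^*$ equals $P(A_N-z)P'$, where $P,P'$ are orthogonal projections of corank at most two. We allow $M$ to be regarded as a map between two subspaces of equal dimension $n$ containing the ranges of these projections. All estimates are uniform in $(t,z)\in\mathcal K$ and in admissible $M$. Put
$$
\Lambda(M)=\max_{r\ge0}\ \det(M^*M+r)\,e^{-r/\sigma}.
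$$

**Lemma 4.** *Let $M,M'$ be admissible for the same $z$.*

*(i) $\Lambda(M)\approx\Lambda(M')$, and $E|\det(M+W)|^{2k}\approx\Lambda(M)^k$ for each integer $k\ge1$.*

*(ii) Let $dv$ be the invariant measure of mass $\pi^{n-1}/(n-1)!$ on unit vectors modulo phase. The measure $(\pi\sigma)^{-n}e^{-|Mv|^2/\sigma}dv$ has mass $\approx1/\Lambda(M)$. Under its normalization, for any $\varepsilon>0$ and any deterministic vector $y$ and matrix $T$ of bounded norm, w.o.p.*
$$
|y^*v|\le N^{\varepsilon-1/2},\qquad \big|v^*Tv-\sigma\,\mathrm{Tr}\,T(M^*M+s)^{-1}\big|\le\varepsilon .
$$

*Proof.* Put $H=M^*M$. The decreasing function $r\mapsto N^{-1}\mathrm{Tr}(H+r)^{-1}$ converges to $\partial_rL(z,r)$. Hence the maximizer $r_M$ in $\Lambda(M)$ satisfies $\sigma\mathrm{Tr}(H+r_M)^{-1}=1$ and $r_M=s+o(1)$.

(i) By interlacing, $\det(M^*M+r)/\det(M'^*M'+r)$ is bounded above and below for $s/2\le r\le 2s$. This gives the first claim.

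For the second we use the duality formula (see Appendix A)
$$
E|\det(M+W)|^{2k}=c_k\sigma^{-k^2}\int_{\mathbb R_+^k}\prod_{i<j}(r_i-r_j)^2\prod_i\det(H+r_i)e^{-r_i/\sigma}dr_i, \tag{5}
$$
where $c_1=1$. Each factor $\det(H+r)e^{-r/\sigma}$ is at most $\Lambda(M)$, and its logarithmic derivative is at most $-1/(2\sigma)$ for $r\ge2t$. This gives the upper bound. Integrating over $r\ge r_M$ gives $E|\det(M+W)|^2\ge\Lambda(M)$. Jensen's inequality then gives the lower bound for all $k$.

(ii) Let $\zeta$ be a centered complex Gaussian vector with covariance $\sigma(H+r_M)^{-1}$, and let $p$ be the density of $|\zeta|^2$. In polar coordinates, the mass in question equals $p(1)/(\pi\Lambda(M))$, and the normalized measure is the law of $\zeta$ given $|\zeta|^2=1$.

The variable $|\zeta|^2$ is a sum of independent exponentials, with mean $1$ and variance of order $1/N$. Its density is log-concave. A log-concave density of unit variance takes a value in $[1/8,1]$ at its mean [17, Lemma 5.5], so $p(1)$ is of order $\sqrt N$.

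Given $\zeta/|\zeta|$, the variable $|\zeta|^2$ has a gamma law of shape $n$, whose density at $1$ is at most $\sqrt n$. By Bayes' formula, our normalized measure has bounded density with respect to the law of $\zeta/|\zeta|$. The two estimates now follow from the standard tail bounds for Gaussian linear and quadratic forms. ∎

From now on fix $0<\gamma<1/10$ and put $\eta=N^{-1+\gamma}$. The next lemma is a Gaussian case of the isotropic local law. A proof is given in Appendix B.

**Lemma 5.** *Let $X=M+W$ with $M$ admissible, let $x,y$ be deterministic vectors of bounded norm, and let $\varepsilon>0$. Then w.o.p.*
$$
\Big|\frac\eta N\mathrm{Tr}(XX^*+\eta^2)^{-1}-\frac{\sqrt s}t\Big|\le\varepsilon,\qquad |y^*(XX^*+\eta^2)^{-1}Xx|\le C,
$$
$$
\big|\eta\,y^*(XX^*+\eta^2)^{-1}y-\sqrt s\;y^*(MM^*+s)^{-1}y\big|\le\varepsilon .
$$

### B. Regular eigenvalues

Now let $M=A_N-z$. If $z$ is a simple eigenvalue of $\Xi(t)$, put $Y=\Xi(t)-z$. Let $u,v$ be the unit null vectors of $Y^*$ and $Y$, and put $O=|u^*v|^{-2}$. Write $P_v=1-vv^*$, and let $Y'$ be the compression of $Y$ to $v^\perp$.

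The first step of the Schur decomposition has Jacobian $|\det Y'|^2$ (see [11, 19]). Therefore
$$
E\sum_iF(\lambda_i,\Xi(t)-\lambda_i)=\int\mu_{t,z}(F(z,\cdot))\,d^2z,
$$
where
$$
\mu_{t,z}(F)=\int dv\,(\pi\sigma)^{-N}e^{-|Mv|^2/\sigma}\,E\big[|\det Y'|^2F(Y)\big],\qquad Y=(M+W)P_v. \tag{6}
$$
Equivalently, $\mu_{t,z}$ is a multiple, independent of $z$, of $e^{-\|Y-M\|_2^2/\sigma}|\det Y'|^2\,dv\,dY$. Here $dY$ is Lebesgue measure on $\mathrm{Hom}(v^\perp,\mathbb C^N)$. The normalization of $\mu_{t,z}$ is the law of $\Xi(t)-z$ under $P_{t,z}$.

We also use the weighted measure $\nu_{t,z}=O\,\mu_{t,z}$. Let $X:v^\perp\to u^\perp$ be the restriction of $Y$. The projection from $u^\perp$ to $v^\perp$ has determinant of modulus $|u^*v|$, so $O|\det Y'|^2=|\det X|^2$. Hence
$$
\nu_{t,z}\ \propto\ e^{-\|Y-M\|_2^2/\sigma}|\det X|^2\,dv\,dY\ \propto\ e^{-\|Y-M\|_2^2/\sigma}|\det X|^4\,dv\,du\,dX. \tag{7}
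$$
The last step is the complex Blaschke–Petkantschin formula $dY\propto|\det X|^2du\,dX$. Finally, put
$$
Q=\eta^2(YY^*+\eta^2)^{-1},\qquad m=N\eta\sqrt s/t .
$$

**Proposition 6.** *The masses of $\mu_{t,z}$ and $\nu_{t,z}$ are $\approx1$. For any $\varepsilon>0$, the following hold w.o.p. under the normalization of $\nu_{t,z}$.*

*(a) $\|Y\|\le C$ and $O\ge N^{1-\gamma/2}$.*

*(b) $|\mathrm{Tr}\,Q/m-1|\le\varepsilon$, $\ |ND\,v^*Qv/m-1|\le\varepsilon$, and $\ |v^*QYM^*u|\le C\eta^2$.*

*(c) Every other eigenvalue $z'$ of $z+Y$ with $(t,z')\in\mathcal K$ satisfies $|z'-z|\ge e^{-\log^2N}$. The angle $\vartheta\in[0,\pi/2]$ between its right eigenvector and $v$ satisfies $\tan\vartheta\ge N^{1/2-\gamma}|z'-z|$.*

We call an eigenvalue with these properties *regular*.

*Proof.* For fixed $v$ and Gaussian $Y=(M+W)P_v$, integration over the column $Wv$ gives
$$
E|\det(MP_v+W)|^{2k}=k!\,\sigma^kE|\det X|^{2k}.
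$$
Together with (6), (7) and Lemma 4, this gives the claim on the masses. It also gives the following description of the normalized $\nu_{t,z}$.

1. The law of $v$ has density $\approx1$ with respect to the law in Lemma 4 (ii).
2. Given $v$, the law of $u$ has density $\approx1$ with respect to that law with $M$ replaced by $(MP_v)^*$.
3. Given $v$, the transfer principle applies from $(M+W)P_v$ to $Y$.
4. Given $(u,v)$, it applies from $P_u(M+W)P_v$ to $X$.

Items 2 and 3 prove (a).

To prove (b), apply Lemma 5 to $X$, with mean $M'=P_uMP_v$ and vectors $y=P_uv$, $x=P_vM^*u$. This gives the first and third estimates. Since $|u^*v|^2=o(\eta)$, it also gives
$$
\frac{v^*Qv}{\eta\sqrt s}\simeq y^*(M'M'^*+s)^{-1}y=v^*R_vv-\frac{|u^*R_vv|^2}{u^*R_vu},\qquad R_v=(MP_vM^*+s)^{-1}.
$$
Here $\simeq$ means that the difference is w.o.p. smaller than any fixed positive number. By item 2 the last term is $\simeq0$.

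Put $R_N=(M^*M+s)^{-1}$ and $\widetilde R_N=(MM^*+s)^{-1}$. The rank-one inversion formula and item 1 give
$$
v^*R_vv=v^*\widetilde R_Nv+\frac{|v^*MR_Nv|^2}{s\,v^*R_Nv}\simeq t\,\mathrm{tr}(R\widetilde R)+\frac{t\,|\mathrm{tr}(bR^2)|^2}{s\,\mathrm{tr}\,R^2}=\frac1{tD}.
$$
This is the second estimate.

For (c), item 3 allows us to fix $v$ and take $Y$ Gaussian. Then $w=Y^*v$ is independent of $Y'$, and $|w|\le C$ w.o.p. If $y$ is a unit eigenvector of $z+Y'$ with eigenvalue $z'$, the corresponding eigenvector of $z+Y$ is $y+v\,w^*y/(z'-z)$. Thus $\tan\vartheta=|z'-z|/|w^*y|$.

Condition on $w$ and apply (6) and Lemma 4 to the $(N-1)$-dimensional Gaussian matrix $z+Y'$. Its eigenvalue intensity is at most $N^C$ on the section of $\mathcal K$. Given an eigenvalue there, $|w^*y|\le N^{\gamma-1/2}$ w.o.p. Hence the expected number of eigenvalues violating (c) is smaller than any power of $1/N$. ∎

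## IV. TIME AVERAGES OF OVERLAPS

### A. The overlap as a divergence

Let $\mathcal M$ be the manifold of pairs $(\Xi,z)$, where $\Xi$ has simple spectrum and $z$ is one of its eigenvalues. It is a covering of an open subset of $\mathbb C^{N\times N}$, with metric $(J,J')=\mathrm{Re}\,\mathrm{Tr}\,J^*J'$. The divergence of a vector field with respect to the Gaussian density of $\Xi(t)$ is
$$
\mathrm{div}_tJ=\mathrm{div}\,J-\frac{2N}t(J,\Xi-A_N).
$$

**Lemma 7.** *The smooth vector field $J_0=-uv^*QY/(v^*u)$ on $\mathcal M$ leaves $z$ fixed, satisfies $\|J_0\|_2^2\le\eta^2O\,v^*Qv$, and has*
$$
\frac12\mathrm{div}_tJ_0=O\,v^*Qv-\mathrm{Tr}\,Q-\frac Nt\,\mathrm{Re}\,\frac{v^*QYM^*u}{v^*u}. \tag{8}
$$

*Proof.* The first claim follows from $J_0v=0$, and the second from $QYY^*Q\le\eta^2Q$.

Write the singular value decomposition $Y=\sum_{k=1}^{N-1}\kappa_kp_kr_k^*$. Put $p_0=u$, $g_k=v^*p_k$ and $q_k=\eta^2/(\kappa_k^2+\eta^2)$. The measure $|\det X|^2dv\,dY$ is invariant under left multiplication of $Y$ by unitary matrices. Thus, under $\nu_{t,z}$ and given $v,\kappa_k,r_k$, the frame $(p_0,\dots,p_{N-1})$ has density proportional to
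$$
\Phi=\exp\{2\,\mathrm{Re}\,\mathrm{Tr}(M^*Y)/\sigma\}
$$
with respect to Haar measure on $\mathrm U(N)$.

For $k\ge1$, let $\mathcal D_k$ be the complexified left-invariant vector field with
$$
\mathcal D_kp_0=p_k,\qquad \mathcal D_kp_k^*=-p_0^*,
$$
which annihilates all other $p_l$ and $p_l^*$. Then
$$
\mathcal D_k(g_0\bar g_k)=|g_k|^2-|g_0|^2,\qquad\mathcal D_kY=0,\qquad\mathcal D_kY^*=-\kappa_kr_ku^* .
$$
Let $f\in C_c^\infty(\mathcal M)$ be real. The Haar integral of $\sum_kq_k\mathcal D_k(fg_0\bar g_k\Phi)$ vanishes. Moreover,
$$
\sum_{k\ge1}q_k\bar g_k\kappa_kr_k=Y^*Qv,\qquad 2\,\mathrm{Re}\sum_{k\ge1}q_kg_0\bar g_k\mathcal D_kf=|g_0|^2(J_0,\nabla f).
$$
Taking real parts, we obtain
$$
\int|g_0|^2(J_0,\nabla f)\,d\nu_{t,z}=-2\int f\Big\{v^*Qv-|g_0|^2\mathrm{Tr}\,Q-\frac1\sigma\mathrm{Re}(g_0\,u^*MY^*Qv)\Big\}d\nu_{t,z}.
$$
Substituting $\nu_{t,z}=|g_0|^{-2}\mu_{t,z}$ and integrating over $z$ gives (8). ∎

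**Lemma 8.** *Let $J$ be a smooth time-dependent vector field on $\mathcal M$, let $0<t_1<t_2$, and let $\theta,x>0$. With probability at least $1-4Ne^{-x}$, along all $N$ paths $(\Xi(t),\lambda_i(t))$,*
$$
\Big|\int_{t_1}^{t_2}\mathrm{div}_tJ\,dt\Big|\le2\theta N\int_{t_1}^{t_2}\|J\|_2^2\,dt+\frac{2x}\theta .
$$

*Proof.* Each real coordinate of $\Xi$ has bracket $t/(2N)$. So the backward Itô integral of $(J,d\Xi)$ exceeds the forward one by $(2N)^{-1}\int\mathrm{div}\,J\,dt$. In reversed time, $\Xi$ is a Brownian bridge with drift $-(\Xi-A_N)/t$. It follows that
$$
\int_{t_1}^{t_2}\mathrm{div}_tJ\,dt=-2N(\mathfrak m+\widehat{\mathfrak m}),
$$
where $\mathfrak m$ and $\widehat{\mathfrak m}$ are the integrals of $J$ against the forward and the reversed noise.

Label the eigenvalues at time $t_1$ for $\mathfrak m$, and at time $t_2$ for $\widehat{\mathfrak m}$. Then $2N\mathfrak m$ and $2N\widehat{\mathfrak m}$ are terminal values of local martingales, each with bracket $\Sigma=2N\int\|J\|_2^2dt$. By the exponential supermartingale inequality, each exceeds $\theta\Sigma/2+x/\theta$ in modulus with probability at most $2e^{-x}$. A union bound completes the proof. ∎

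### B. Proof of Theorem 1: diagonal overlaps

We may assume $c<1$, and we take $\gamma=c/10$. Let $\mathcal K'\subset\Omega$ be a compact neighbourhood of $\mathcal K$. Choose $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le1$ and $\varphi=1$ on $\mathcal K'$, and write $\varphi_i=\varphi(t,\lambda_i(t))$.

Apply Proposition 6 on the support of $\varphi$. By Markov's inequality, for every $C$, w.o.p.
$$
\sum_i\int\varphi_iO_{ii}\,\mathbf 1(\lambda_i(t)\text{ is not regular})\,dt\le N^{-C}. \tag{9}
$$

Put $J=\varphi DJ_0/(2m)$. The scalar factor depends only on $(t,z)$, so it is not differentiated in $\mathrm{div}_tJ$. At a regular eigenvalue, Lemma 7 and Proposition 6 (b) give
$$
\Big|\mathrm{div}_tJ-\varphi\Big(\frac ON-D\Big)\Big|\le C\varphi\,(\varepsilon+\eta\sqrt N)\Big(\frac ON+1\Big),\qquad N\|J\|_2^2\le C\eta\,\varphi\frac ON .
$$
Here $\eta\sqrt N\to0$. At any eigenvalue, both left-hand sides are at most $N^{C}\varphi O$, so the irregular times are negligible by (9).

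Divide the time axis into *cells* of length $h=N^{-1+4\gamma}$. Apply Lemma 8 with $\theta=N^{1-2\gamma}$ and $x=N^\gamma$ to each cell meeting the support of $\varphi$. Since $\theta\eta\to0$ and $x/\theta=o(h)$, w.o.p. we have, for all $i$ and all cells $I'$,
$$
\Big|\int_{I'}\varphi_i\Big(\frac{O_{ii}}N-D\Big)dt\Big|\le C\varepsilon\int_{I'}\varphi_i\Big(\frac{O_{ii}}N+1\Big)dt+o(h).
$$
For small $\varepsilon$ this implies
$$
\int_{I'}\varphi_i\frac{O_{ii}}N\,dt\le Ch,\qquad\Big|\int_{I'}\varphi_i\Big(\frac{O_{ii}}N-D\Big)dt\Big|\le C\varepsilon h. \tag{10}
$$
An interval is a union of cells and at most two end pieces, each of which contributes $O(h)$. Since $\varepsilon$ is arbitrary, (4) follows for $i=j$.

### C. Proof of Theorem 1: off-diagonal overlaps

Define $\ell$ by $\ell^2=N^{-1+7\gamma}$. By (10), w.o.p. the local martingale $\int\varphi_i\,d\lambda_i$ oscillates by at most $N^\gamma\sqrt h=o(\ell)$ on each cell. Consequently, an eigenvalue that visits $\mathcal K$ during a cell stays in $\mathcal K'$ throughout that cell and moves by at most $\ell/4$.

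Let $i\ne j$ and $\Delta=\lambda_i-\lambda_j$, and let $\vartheta$ be the angle between $v_i$ and $v_j$. We have
$$
|O_{ij}|\le\frac{O_{ii}+O_{jj}}2\cos\vartheta,\qquad\frac{d\langle\Delta,\bar\Delta\rangle}{dt}=\frac{\|\Pi_i-\Pi_j\|_2^2}N\ge\frac{O_{ii}}N\sin^2\vartheta. \tag{11}
$$
The last inequality follows on multiplying $\Pi_i-\Pi_j$ on the left by $P_{v_j}$.

We first show that two eigenvalues do not stay close for long. Suppose that both lie in $\mathcal K'$, that $\lambda_i$ is regular, and that $|\Delta|\le\ell$. Then Proposition 6 (a), (c) give $|\Delta|\ge e^{-\log^2N}$ and
$$
\frac1{|\Delta|^2}\frac{d\langle\Delta,\bar\Delta\rangle}{dt}\ge\frac{N^{-\gamma}}{|\Delta|^2+N^{2\gamma-1}}\ge\frac{N^{-\gamma}}{2\ell^2}. \tag{12}
$$

The process $\log|\Delta|$ is a linear Brownian motion run with the clock $\frac12\int|\Delta|^{-2}d\langle\Delta,\bar\Delta\rangle$. It stays below $\log N$ w.o.p. on the bounded time range under consideration. The time spent by a linear Brownian motion in $[-\log^2N,\log N]$ before it hits $\log N$ has an exponential tail on the scale $\log^4N$. Hence w.o.p.
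$$
\int\mathbf 1\big(|\Delta|\ge e^{-\log^2N}\big)\frac{d\langle\Delta,\bar\Delta\rangle}{|\Delta|^2}\le N^\gamma .
$$
By (12) and (9), the total time during which both eigenvalues lie in $\mathcal K'$ and $|\Delta|\le\ell$ is $O(N^{-1+9\gamma})$. This holds w.o.p. for all pairs.

Now consider the cells meeting $I$. If $|\Delta|\le\ell/2$ at some time in such a cell, then $|\Delta|\le\ell$ throughout it. These cells therefore have total length $O(N^{-1+9\gamma})$. By (10) and (11) they contribute $O(N^{-1+9\gamma})$ to $\int|O_{ij}|\,dt/N$.

On the remaining cells, $\cos\vartheta\le2N^{\gamma-1/2}/\ell=o(1)$ whenever at least one of the two eigenvalues is regular. By (9)–(11) these cells contribute $o(|I|+h)$. This proves (4) for $i\ne j$.

### D. Proof of Theorem 1: conditioning on a point

Suppose that a path $\Xi(\cdot)$ on $[t_0,\infty)$ violates (4). For large $N$ and $|\zeta|\le N^{-2}$, the translated path $\Xi(\cdot)+\zeta$ has the same overlaps. It therefore violates (4) with $(\mathcal K,\varepsilon)$ replaced by $(\mathcal K',\varepsilon/2)$.

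By (6), $\mu_{t_0,z}\le C'\mu_{t_0,z+\zeta}$ on the set $\{\|Y\|\le C\}$. Integrate over $\zeta$ and recall that $\mu_{t_0,z}$ has mass $\approx1$. The $P_{t_0,z}$-probability of a violation with $\|Y\|\le C$ is then at most a power of $N$ times the unconditioned probability of a violation.

Finally, $\|Y\|\le C$ w.o.p. under $P_{t_0,z}$, by Proposition 6 and $\mu_{t_0,z}\le\nu_{t_0,z}$. This completes the proof of Theorem 1. ∎

## V. LIMIT PROCESSES

### A. Inaccessibility of the edge

No regularity of $\partial\Omega$ is assumed in the next lemma.

**Lemma 9.** *A solution of (3) started at any point of $\Omega$ almost surely never reaches $\partial\Omega$. Moreover, $\int_{\Omega_t}\rho(t,z)\,d^2z=1$ for all $t>0$.*

*Proof.* At $r=s$ we have
$$
\partial_z\partial_{\bar z}L=s\,\mathrm{tr}(R\widetilde R),\qquad\partial_r\partial_zL=\mathrm{tr}(R^2b^*),\qquad\partial_r^2L=-\mathrm{tr}\,R^2.
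$$
The function $U=L(z,s)-s/t$ therefore satisfies $\partial_z\partial_{\bar z}U=\pi\rho$ and $\partial_tU=s/t^2$. Also $\partial_ts=1/(t^2\mathrm{tr}\,R^2)$ and $\partial_zs=\mathrm{tr}(R^2b^*)/\mathrm{tr}\,R^2$. With $w=D\rho=s/(\pi t^2)$, we obtain
$$
\partial_t\rho=\tfrac14\nabla^2w,\qquad|\nabla s|^2\le4\pi t^2\rho\,\partial_ts,\qquad\rho\le\frac2{\pi t}. \tag{13}
$$
For the last bound, the Cauchy–Schwarz inequality shows that each term in the braces in (2) is at most $\mathrm{tr}\,R=1/t$.

Fix $t_1$, and let $f(t,z)$ be the probability that the solution started at $(t,z)$ reaches $\partial\Omega$ by time $t_1$. In $\Omega\cap\{t<t_1\}$ this function is a smooth solution of $\partial_tf+\frac14D\nabla^2f=0$. It tends to zero locally uniformly as $t\uparrow t_1$. By (13),
$$
\partial_t(\rho f^2)=\tfrac14\mathrm{div}(f^2\nabla w-w\nabla f^2)+\tfrac12w|\nabla f|^2 .
$$

Let $F=\chi(s)$, where $\chi$ is smooth, nondecreasing, and zero near $0$. Over any time interval $[t_0,t_1]$, $F$ has compact support in $\Omega$. Integration by parts gives
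$$
\frac d{dt}\int\rho f^2F^2=\int f^2\Big\{\rho\,\partial_tF^2-\frac14\nabla w\cdot\nabla F^2\Big\}+\int w\Big\{fF\,\nabla f\cdot\nabla F+\frac12F^2|\nabla f|^2\Big\}.
$$
The first brace is nonnegative by (13), and the second is at least $-\frac12|\nabla F|^2$. Using (13) again,
$$
\int\rho f^2F^2\,d^2z\Big|_{t=t_0}\le2\int_{t_0}^{t_1}\!\!\int\rho\,s\chi'(s)^2\,\partial_ts\;d^2z\,dt\le\frac{4|\Omega_{t_1}|}{\pi t_0}\int_0^\infty r\chi'(r)^2dr .
$$
With logarithmic cutoffs we can let $\chi\to1$ on $(0,\infty)$ while the last integral tends to zero. Thus $f(t_0,\cdot)=0$ almost everywhere, and hence everywhere by continuity.

For the second claim, put $s=0$ outside $\Omega_t$ and let $\delta>0$. The function $z\mapsto(\partial_zL)(z,\max(s,\delta))$ is locally Lipschitz and is asymptotic to $1/z$ at infinity. Green's formula gives
$$
1=\int_{\{s>\delta\}}\rho\,d^2z+\frac1\pi\int_{\{s\le\delta\}}(\partial_z\partial_{\bar z}L)(z,\delta)\,d^2z .
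$$
The last integrand lies between $0$ and $\delta\,\mathrm{tr}(b^*b+\delta)^{-2}$. On $\{s\le\delta\}$ this bound is at most $1/t$, and it is $O(\delta|z|^{-4})$ at infinity. For $z\notin\Omega_t$ it tends to zero with $\delta$, because $\mathrm{tr}(b^*b)^{-1}\le1/t$. Dominated convergence completes the proof. ∎

### B. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* By Theorem 1, the conditional probability given $\Xi(t_0)$ that (4) fails after time $t_0$ tends to zero in probability. Countably many triples $(\mathcal K,\varepsilon,c)$ suffice. Passing to subsequences, we may therefore assume that the matrices $\Xi(t_0)$ are deterministic, that all these failure probabilities tend to zero, and that the $k$ chosen starting points converge in $K$.

(i) Fix $t_1>t_0$ and $\delta>0$. By Lemma 9 there is a compact $\mathcal K\subset\Omega$ whose interior contains the $k$ limiting diffusions on $[t_0,t_1]$ with probability at least $1-\delta$. Extend $D|_{\mathcal K}$ to a smooth positive function that is constant outside a compact set. When one of the $k$ eigenvalues first leaves $\mathcal K$, continue all $k$ paths as independent solutions of (3) with this modified coefficient.

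By (1) and (4), the brackets of the resulting continuous local martingales differ from $\delta_{ij}\int D\,dt$ by $o(1)$ in probability, uniformly on $[t_0,t_1]$. The modified martingale problem is well posed. By the diffusion approximation theorem [9, Theorem 7.4.1], the paths converge to independent solutions of the modified equation.

With limiting probability at least $1-\delta$, no modification occurs. Since $\delta$ is arbitrary and the law of (3) is continuous in the starting point, (i) follows.

(ii) Let $\mathcal K$ be a neighbourhood of $\{t_0\}\times K$, and use (4) with $c/2$ in place of $c$. Until the exit from $\mathcal K$, the brackets accumulated in a time $O(\tau_N)$ are $O(\tau_N)$. The displacements are thus $O(\sqrt{\tau_N})$ in probability. So, with probability tending to one, no exit occurs and $D$ changes by $o(1)$ along each path.

The rescaled conformal local martingales therefore have brackets tending to $\delta_{ij}r$. The martingale central limit theorem gives (ii). ∎

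*Proof of Corollary 3.* Let $\Psi$ be a bounded Lipschitz function on $C([t_0,\infty),\mathbb C)$. By Sec. II.B and Lemma 9, the empirical measure at time $t_0$ converges to $\rho(t_0,z)\mathbf 1_{\Omega_{t_0}}d^2z$.

Theorem 2 (i) with $k=2$ shows that the conditional variance of $N^{-1}\sum_i\Psi(\lambda_i)$ given $\Xi(t_0)$ tends to zero. With $k=1$ it shows that the conditional mean tends to $E\Psi(Z)$, where $Z$ solves (3) with initial density $\rho(t_0,\cdot)$.

Comparing with the limit of the empirical measure at a later time $t$, we see that $Z(t)$ has density $\rho(t,\cdot)$. The laws obtained for different $t_0$ are therefore consistent, and they define the required process on $(0,\infty)$. ∎

## VI. CONCLUDING REMARKS

We have shown that the eigenvalue process of non-hermitian Brownian motion becomes autonomous as $N\to\infty$. The eigenvectors average out on short time scales and survive only through the coefficient $D$. This gives an affirmative answer to the question of [14] for complex matrices of large size. The following problems are not settled here.

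(i) In a time of order $1/N$ an eigenvalue moves by one mean spacing, and Theorem 1 does not reach this scale. Is there a limiting infinite particle system on it, independent of $a$ up to scaling?

(ii) Our estimates are uniform only on compact subsets of $\Omega$. How do the eigenvalues at microscopic distance from the edge move?

(iii) Does the same averaging hold for real and quaternion matrices, and for multiplicative Brownian motion on $\mathrm{GL}(N,\mathbb C)$?

## APPENDICES

### A. PROOF OF THE DUALITY FORMULA

Formula (5) is known [10, 16], and we include a short proof. For a $k\times k$ matrix $S$, let $r_1,\dots,r_k$ be the eigenvalues of $S^*S$, and put
$$
F(M,S)=\det\begin{pmatrix}1\otimes M&S\otimes1\\-S^*\otimes1&1\otimes M^*\end{pmatrix}=\prod_{i=1}^k\det(M^*M+r_i).
$$
Write $F$ as a Berezin integral in Grassmann variables $(\psi,\chi)$. The Laplacians $\sum\partial_{M_{ij}}\partial_{\bar M_{ij}}$ and $\sum\partial_{S_{ab}}\partial_{\bar S_{ab}}$ insert, respectively, the factors
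$$
\sum\bar\psi_{ai}\psi_{aj}\bar\chi_{bj}\chi_{bi}\qquad\text{and}\qquad-\sum\bar\psi_{ai}\chi_{bi}\bar\chi_{bj}\psi_{aj}.
$$
These are equal, so the two heat semigroups agree on the polynomial $F$. Hence $EF(M+W,0)=EF(M,S)$, where $S$ has independent centered complex Gaussian entries of variance $\sigma$. Inserting the Laguerre density of the $r_i$ gives (5).

### B. PROOF OF LEMMA 5

Choose $\omega=\sqrt s+o(1)$ such that $\omega-th_0=\eta$, where $h_0=\frac\omega N\mathrm{Tr}(MM^*+\omega^2)^{-1}$. This is possible by the intermediate value theorem, and $h_0=\sqrt s/t+o(1)$.

For $0\le r\le t$ put $X_r=M+N^{-1/2}B(r)$ and $\eta_r=\omega-rh_0$, and define
$$
H_r=\begin{pmatrix}0&X_r\\X_r^*&0\end{pmatrix},\qquad G_r=(H_r-i\eta_r)^{-1},\qquad h_r=\frac{\mathrm{Tr}\,G_r}{2iN}.
$$
The upper blocks of $G_t$ are $i\eta(X_tX_t^*+\eta^2)^{-1}$ and $(X_tX_t^*+\eta^2)^{-1}X_t$. It suffices to show that $h_r$ and the entries $p^*G_rq$, for $p,q\in\{(y,0),(0,x)\}$, change by $o(1)$ w.o.p.

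The two diagonal blocks of $G_r$ have the same trace. Itô's formula therefore gives
$$
dG_r=-G_r\,dH_r\,G_r+i(h_r-h_0)G_r^2\,dr .
$$
We use repeatedly the identity $G_rG_r^*=\mathrm{Im}\,G_r/\eta_r$.

Stop when $|h_r-h_0|$ first equals $(N\eta_r)^{-1/2}$. The martingale part of $h_r$ has bracket at most
$$
C\int_0^r\frac{h_{r'}\,dr'}{N^2\eta_{r'}^3}\le \frac{C}{(N\eta_r)^{2}}.
$$
By a dyadic union bound, this martingale is w.o.p. at most $N^{\gamma/10}/(N\eta_r)$ in modulus for all $r$. The drift of $h_r$ is at most $|h_r-h_0|\,h_r/\eta_r$ in modulus, and $\exp\int_{r'}^r(h/\eta)\le C\eta_{r'}/\eta_r$. Gronwall's inequality gives
$$
|h_r-h_0|\le\frac{CN^{\gamma/10}\log N}{N\eta_r}.
$$
Since $N\eta_r\ge N^\gamma$, w.o.p. the stopping time is not reached.

Next stop also when one of the entries $p^*G_rq$ has changed by $1$. Until then $|G_rp|^2$ and $|G_rq|^2$ are at most $C/\eta_r$. Each entry thus has drift at most $C(N\eta_r)^{-1/2}/\eta_r$ and bracket rate at most $C/(N\eta_r^2)$. These integrate to $O(N^{-\gamma/2})$ and $O(N^{-\gamma})$. The entries therefore change by at most $N^{-\gamma/4}$ w.o.p., which proves the lemma. ∎
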